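\documentclass[12pt,reqno]{amsart}
\title{Motivic classes of alternating groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcounter{result}
\newtheorem{problem}[result]{Problem}
\newtheorem{lemma}[result]{Lemma}
\newtheorem{theorem}[result]{Theorem}
\newtheorem{corollary}[result]{Corollary}
\newtheorem{theoremx}{Theorem}
\renewcommand\thetheoremx{\Alph{theoremx}}
\newtheorem{lemmax}[theoremx]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[result]{Definition}
\newtheorem{example}[result]{Example}

\newcommand\A{\mathbb A}
\newcommand\Gm{\mathbb G_{\mathrm m}}
\newcommand\LL{\mathbb L}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\Alt{\mathfrak A}
\newcommand\Sy{\mathfrak S}
\newcommand\cR{\mathcal R}
\newcommand\cT{\mathcal T}
\newcommand\cC{\mathcal C}
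\newcommand\cN{\mathcal N}
\newcommand\Kvar{K_0(\mathrm{Var}_k)}
\newcommand\Kst{K_0(\mathrm{Stck}_k)}
\DeclareMathOperator\Conf{Conf}
\DeclareMathOperator\OConf{OConf}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Res{Res}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\disc{disc}
\DeclareMathOperator\sgn{sgn}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\base{base}
\DeclareMathOperator\tot{tot}
\DeclareMathOperator\Eul{Eul}

\begin{document}
\begin{abstract}
We show that the classifying stack of the alternating group $\Alt_n$
has class~$1$ in the Grothendieck ring of algebraic stacks,
over any field in which $n!$ is invertible.
We also show that the quotient of affine space by~$\Alt_n$
has the class of affine space in the Grothendieck ring of varieties.
Both identities hold integrally, with no completion.
The proof compares two Euler products
for the fixed locus of an involution on Calogero--Moser space.
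\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Over a finite field, the classifying stack $BG$ of a finite group~$G$
has exactly one point, once each torsor is weighted by
the reciprocal of the order of its automorphism group.
So uniform a count invites a geometric explanation.
Ekedahl \cite{ekedahl_stacks} constructed the ring in which to look for one,
the Grothendieck ring $\Kst$ of finite type algebraic stacks
with affine stabilizers over a field~$k$.
It is obtained from the Grothendieck ring of varieties $\Kvar$
by inverting the class $\LL$ of the affine line
and the classes $\LL^i-1$ for $i\geq1$.
The geometric form of the count is the \emph{expected class formula}
\[
[BG]=1\qquad\text{in }\Kst.
\]

The formula is not always true.
Ekedahl showed that it fails over~$\Q$ for the cyclic group of order~$47$,
and over any field of characteristic zero for
Saltman's and Bogomolov's counterexamples to Noether's problem
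\cite{ekedahl_finite}.
In the other direction he proved it for the symmetric groups~$\Sy_n$;
see also the proof of Landesman and Scavia \cite[Appendix~A]{lvw}.
Martino proved it for the finite subgroups of $\GL_3(\mathbb C)$,
among them $\Alt_4$ and~$\Alt_5$ \cite{martino}.

What makes the symmetric group tractable is that $\A^n/\Sy_n$
is again an affine space, the space of monic polynomials~$f$ of degree~$n$.
For the alternating group the quotient is the hypersurface
\[
y^2=\disc(f).
\]
This hypersurface has $q^n$ points over a finite field of odd order~$q$,
because the quadratic character of the discriminant
is the M\"obius function up to sign,
and the M\"obius function sums to zero in each degree $n\geq2$.
But this argument rests on a cancellation of signs.
It gives no hint of how to cut the hypersurface into pieces.

\begin{problem}\label{prob}
Does the expected class formula hold for the alternating groups?
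\end{problem}

As far as we know, the problem is open for every $n\geq6$,
even over the complex numbers.
Its birational counterpart is Noether's problem for~$\Alt_n$,
which Maeda solved for $n=5$ \cite{maeda}
and which Scavia, Tschinkel, and Zhang have just solved for all~$n$
\cite{stz}: the variety $\A^n/\Alt_n$ is rational.
Their theorem describes a dense open subset of the quotient,
whereas its class depends on the complement as well.
The difference is a real one.
For instance, Scavia found a torus whose classifying stack is stably rational
but violates the analogue of the expected class formula \cite{scavia}.

In this article we solve Problem~\ref{prob} in characteristic zero,
and more generally whenever the characteristic does not divide~$n!$.

\begin{theoremx}\label{thmA}
Let $n\geq2$ and let $k$ be a field in which $n!$ is invertible.
Then $[B\Alt_n]=1$ in $\Kst$.
\end{theoremx}

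The proof takes place almost entirely in the Grothendieck ring of varieties,
and it computes the quotient varieties before anything is inverted.

\begin{theoremx}\label{thmB}
Under the same hypotheses, for every $N\geq1$,
\[
[(\A^N)^n/\Alt_n]=\LL^{Nn}\qquad\text{in }\Kvar.
\]
Moreover, for every $c\in k^\times$ the hypersurface $y^2=c\disc(f)$
in~$\A^{n+1}$ has class~$\LL^n$.
\end{theoremx}

Neither theorem inverts an integer or passes to a completion.
This matters because the Grothendieck ring of varieties
has additive torsion \cite{torsion}
and $\LL$ is a zero divisor in it \cite{borisov},
so that an identity of classes cannot be checked
with rational coefficients or after localization.
The theorems do not cover the characteristics $p\leq n$.
There our method meets two obstacles that we have not overcome:
the matrices below acquire automorphisms,
and their eigenvalues can be inseparable.

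The geometric input is the Calogero--Moser space of Wilson \cite{wilson},
which classifies pairs of matrices $X$ and~$Y$
such that $XY-YX+1$ has rank one.
The idea of applying these matrices to the alternating group
appears first in \cite{stz}.
If $X$ is diagonal with entries~$x_i$,
one may take for~$Y$ the skew-symmetric matrix with entries $1/(x_i-x_j)$,
and a Pfaffian then furnishes a square root of the discriminant.
What we add is a description of a whole variety of such pairs,
including the strata on which eigenvalues collide,
and a way to do exact bookkeeping with those strata.

The bookkeeping is the subject of Section~\ref{sec:dc}.
We work in a Grothendieck ring of varieties equipped with a double cover,
and define Euler products in it with a sign rule
that accounts for discriminants.

In Section~\ref{sec:cm} we study the locus of Calogero--Moser space
on which $X$ is self-adjoint and $Y$ is skew-adjoint
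for a symmetric bilinear form.
Sorting the points of this locus by the spectrum of~$X$
gives one Euler product for its class,
and sorting them by the spectrum of~$Y$ gives another.
The resulting identity is our key lemma, Lemma~\ref{key}.

The first product contains the discriminant double cover as its main term.
The second is made of affine spaces and tori.
In Section~\ref{sec:disc} we conclude by induction that the class
of the discriminant cover lies in a small subring,
on which point counts are faithful, and so we can evaluate it.
Section~\ref{sec:synth} deduces the two theorems
and extends Theorem~\ref{thmA} to fiber products with a symmetric group.

\subsection{Notational conventions}
Let $k$ be a field of characteristic different from~$2$,
and let $K$ denote an arbitrary field containing~$k$.
If $k$ has characteristic $p>0$ then all matrices,
configurations, and symmetric powers are assumed to have size less than~$p$,
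and all power series in~$t$ are read modulo~$t^p$.
In particular, every eigenvalue that we meet is separable.

A \emph{variety} is a quasi-projective scheme over a field.
The coordinate on $\Gm$ is called~$s$.
For a variety~$B$, let $\OConf_n(B)\subseteq B^n$
be the variety of $n$-tuples of distinct points,
let $\Conf_n(B)=\OConf_n(B)/\Sy_n$,
and let $\sgn$ denote the double cover $\OConf_n(B)/\Alt_n$ of $\Conf_n(B)$.

The discriminant $\disc E$ of an \'etale $K$-algebra~$E$
is the determinant of its trace form, modulo squares.
It corresponds to the sign of the Galois action on the geometric points of~$E$.
If $b$ is a nondegenerate symmetric bilinear form of rank~$r$ over~$E$ then
\begin{equation}\label{eq:transfer}
\det(\tr_{E/K}b)=(\disc E)^r\,N_{E/K}(\det b)
\qquad\text{modulo squares.}
\end{equation}

\section{Double covers}\label{sec:dc}
In this section we set up the ring in which the main computation takes place.
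Section~\ref{sec:dc:ring} defines the ring,
Section~\ref{sec:dc:norm} shows that Weil restriction is well defined on its classes,
and Section~\ref{sec:dc:euler} constructs Euler products.
The last construction is a signed variant of the power structure of
Gusein-Zade, Luengo, and Melle-Hern\'andez \cite{glm}
and of Bilu's motivic Euler products \cite{bilu}.

\subsection{The Grothendieck ring}\label{sec:dc:ring}
Let $B$ be a variety.
A \emph{pair} over~$B$ is a variety~$Z$ over~$B$
together with a class $d\in H^1(Z,\mu_2)$, that is, an \'etale double cover.
Let $\cR(B)$ be the abelian group generated by the isomorphism classes of pairs,
subject to the relations
\[
[Z,d]=[Z',d]+[Z\setminus Z',d],\qquad Z'\subseteq Z\text{ closed}.
\]
It is a ring under $[Z,d]\cdot[Z',d']=[Z\times_BZ',dd']$.
An element is \emph{effective} if it is the class of a pair.
We write $\langle a\rangle$ for the cover obtained
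by extracting a square root of a unit~$a$,
and we omit $d$ from the notation when it is trivial.
Put $\cR(K)=\cR(\Spec K)$ and $\cR=\cR(k)$.

\begin{lemma}\label{lem:fiber}
\leavevmode
\begin{enumerate}
\item An element of $\cR(B)$ is zero if its pullback to
the residue field of each point of~$B$ is zero.
\item Let $\varphi\colon Z'\to Z$ be a morphism over~$B$.
Suppose that for every field~$K$, the map $\varphi$ is bijective on $K$-points
and the covers $d'$ and $\varphi^*d$ agree at each $K$-point.
Then $[Z',d']=[Z,d]$.
\end{enumerate}
\end{lemma}

\begin{proof}
A relation over a generic point of~$B$ involves finitely many
varieties, covers, and isomorphisms,
so it spreads out to a nonempty open subset.
The first part follows by Noetherian induction.
For the second, apply the first part over the base~$Z$:
each reduced fiber of~$\varphi$ is a single rational point.
\end{proof}

By Galois descent, it is enough to check bijectivity
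over separably closed fields.

There are two additive maps from $\cR$ to $\Kvar$.
The map $\base$ sends $[Z,d]$ to the class of~$Z$,
and the map $\tot$ sends it to the class of the total space of~$d$.
The first is a ring homomorphism, and it is a retraction onto
the subring $\Kvar\subseteq\cR$ of classes with trivial cover.
The two maps agree on the ideal generated by
\[
\gamma=[\Gm,\langle s\rangle].
\]

\begin{lemma}\label{lem:gamma}
For every $x\in\cR$ we have $\gamma x=\gamma\base(x)$ and
$\tot(\gamma x)=(\LL-1)\base(x)$.
\end{lemma}

\begin{proof}
After stratifying we may assume that $x=[Z,\langle a\rangle]$ for a unit~$a$.
The substitution $s\mapsto as$ identifies
$(Z\times\Gm,\langle as\rangle)$ with $(Z\times\Gm,\langle s\rangle)$,
and the total space of the latter is $Z\times\Gm$.
\end{proof}

A \emph{monomial} is an element $\LL^e\langle c\rangle$ of~$\cR$
with $e\geq0$ and $c\in k^\times$.
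Let $\cT_0$ be the additive span of the monomials and let
\[
\cT=\cT_0+\Z[\LL]\gamma.
\]
Then $\cT_0$ is a subring of~$\cR$, and so is $\cT$, by Lemma~\ref{lem:gamma}.

\subsection{Norms}\label{sec:dc:norm}
Let $E$ be an \'etale $K$-algebra and $(Z,d)$ a pair over~$E$.
Over a separable closure of~$K$, the Weil restriction $\Res_{E/K}Z$
is the product of the conjugates of~$Z$,
and the product of the conjugates of~$d$ descends to a cover of $\Res_{E/K}Z$.
We call the resulting pair the \emph{norm} $N_{E/K}(Z,d)$.
The norm of a product is the product of the norms,
and the norm of a monomial~$\ell$ has class $\ell^{[E:K]}$.

\begin{lemma}\label{lem:norm}
The class of $N_{E/K}(Z,d)$ in $\cR(K)$ depends only on
the class of $(Z,d)$ in $\cR(\Spec E)$.
\end{lemma}

\begin{proof}
We suppress the covers and induct on the rank of~$E$, for all fields~$K$ at once.
Cutting $Z$ into a closed subvariety and its complement
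changes the norm by a morphism as in Lemma~\ref{lem:fiber}(2),
so it does not change the class of the norm.

Suppose $[Z]=[Z']$.
Then for some pair~$W$, the pairs $Z\sqcup W$ and $Z'\sqcup W$
are related by a sequence of cuts, so their norms have the same class.
The norm of $Z\sqcup W$ maps to the finite \'etale $K$-scheme
of decompositions $E=E'\times E''$,
with fibers $N_{E'}(Z)\times N_{E''}(W)$.
By induction, the class of a fiber with $E''\neq0$
is unchanged if we replace $Z$ by~$Z'$.
Subtracting these fibers leaves $[N_{E/K}Z]=[N_{E/K}Z']$.
\end{proof}

\subsection{Euler products}\label{sec:dc:euler}
Let $B$ be a $k$-variety and let $F=1+\sum_{r\geq1}F_rt^r$
be a series with effective coefficients $F_r=[Z_r,d_r]$ in $\cR(B)$.
A \emph{labeled configuration} is a finite set of points of~$B$,
each equipped with a \emph{weight} $r\geq1$
and a \emph{label}, which is a point of $Z_r$ above it.
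The labeled configurations with $n_r$ points of weight~$r$ form a variety,
the quotient by $\prod_r\Sy_{n_r}$ of an open subset of $\prod_rZ_r^{n_r}$.
We equip this variety with the product of the covers~$d_r$ at all of the labels
and of the covers $\sgn$ of $\Conf_{n_r}(B)$ for all odd~$r$.

\begin{definition}
The \emph{Euler product} $\Eul_B(F)\in\cR[[t]]$ is the series
whose coefficient of~$t^n$ is the class of
the variety of labeled configurations of total weight~$n$.
\end{definition}

Forgetting the labels gives a map to a variety of weighted configurations.
A $K$-point of the target consists of \'etale $K$-algebras~$E_r$
with maps $\Spec E_r\to B$, and the fiber above it has class
\begin{equation}\label{eq:fiber}
\prod_r\langle\disc E_r\rangle^r\,N_{E_r/K}(F_r).
\end{equation}
By Lemmas~\ref{lem:fiber} and~\ref{lem:norm},
the Euler product therefore depends only on the classes~$F_r$.

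\begin{lemma}\label{lem:hom}
The Euler product extends uniquely to a group homomorphism
\[
\Eul_B\colon 1+t\cR(B)[[t]]\to1+t\cR[[t]],
\]
and $\Eul_B(F)$ modulo~$t^n$ depends only on $F$ modulo~$t^n$.
\end{lemma}

\begin{proof}
Let $F$ and $G$ have effective coefficients.
To give a labeled configuration for~$F$ and another for~$G$
is to give one for~$FG$, supported on the union of the two supports.
If $S$ and~$S'$ are the sets of points of odd weight in the first two configurations,
then the set of points of odd weight in the third is their symmetric difference,
and the sign of a permutation of the symmetric difference
is the product of its signs on $S$ and~$S'$.
So the covers agree, and Lemma~\ref{lem:fiber} gives
$\Eul_B(FG)=\Eul_B(F)\Eul_B(G)$.

For an arbitrary series~$F$ we can choose effective coefficients for~$G$,
one at a time, so that $FG$ also has effective coefficients.
We then set $\Eul_B(F)=\Eul_B(FG)/\Eul_B(G)$,
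which is well defined by the first paragraph.
The last claim is clear for effective coefficients, and the general case follows.
\end{proof}

We apply $\Eul_B$ to series over~$\cR$ by pulling them back to~$B$.
Two kinds of Euler product can be read off from the definition.
To state the second, let $W$ be a variety over~$B$ and $a$ a unit on~$W$, and put
\[
\sigma^j_B(W,a)=\bigl[\Sym^j_BW,\ \langle a(w_1)\cdots a(w_j)\rangle\bigr]\in\cR(B).
\]
We omit the subscript when the base is $\Spec k$.
The elementary symmetric functions show that for $j\geq1$,
\begin{equation}\label{eq:sym}
\sigma^j(\A^1,1)=\LL^j,\qquad
\sigma^j(\Gm,1)=\LL^{j-1}(\LL-1),\qquad
\sigma^j(\Gm,s)=\LL^{j-1}\gamma.
\end{equation}

\begin{lemma}\label{lem:values}
Let $\ell$ be a monomial.
\begin{enumerate}
\item If $r$ is odd then
$\Eul_B(1+\ell t^r)=\sum_{j\geq0}[\Conf_j(B),\sgn]\,\ell^jt^{rj}$.
\item If $r$ is even then
$\Eul_B\bigl(\sum_{j\geq0}\sigma^j_B(W,a)\ell^jt^{rj}\bigr)
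=\sum_{j\geq0}\sigma^j(W,a)\ell^jt^{rj}$.
\item We have
$\sum_j\sigma^j(\A^1\times W,a)\,t^{2j}=\sum_j\sigma^j(W,a)\,\LL^jt^{2j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:fiber} we may assume in the first two parts that $\ell=1$.
The first part is then the definition.
The second follows from Lemma~\ref{lem:fiber},
because an effective zero-cycle on~$W$ is a finite set of points of~$B$
together with a nonzero effective zero-cycle in the fiber above each.
For the third part, take $B=W$ in the second and use
$\sigma^j_W(\A^1\times W,a)=\LL^j\sigma^j_W(W,a)$.
\end{proof}

The third part is a version with covers of a lemma of Totaro
\cite[Lemma~4.4]{goettsche}.

\section{Calogero--Moser spaces}\label{sec:cm}
The purpose of this section is to produce an identity between two Euler products.
Sections~\ref{sec:cm:def} and~\ref{sec:cm:nil} describe Calogero--Moser space
and the fibers of its characteristic polynomial map.
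Over the complex numbers this material is due to Wilson \cite{wilson};
we give proofs because we need it over arbitrary fields.
Section~\ref{sec:cm:inv} introduces two involutions,
and Section~\ref{sec:cm:key} compares their fixed loci.

\subsection{Definition}\label{sec:cm:def}
A \emph{Calogero--Moser datum} of size~$n$ consists of a vector bundle~$V$ of rank~$n$,
endomorphisms $X$ and~$Y$, a section $u$ of~$V$, and a section $w$ of~$V^*$, such that
\begin{equation}\label{eq:cm}
XY-YX+1=u\otimes w.
\end{equation}

\begin{lemma}\label{lem:cm}
Calogero--Moser data have no nontrivial automorphisms,
and their isomorphism classes are represented by a smooth affine $k$-variety~$\cC_n$.
\end{lemma}

\begin{proof}
Over a field, let $V'$ be the subspace generated by~$u$ under $X$ and~$Y$.
On $V/V'$ we have $XY-YX=-1$.
Taking traces shows that $\dim V/V'$ is zero in~$K$, so $V'=V$.
By Nakayama's lemma $u$ generates~$V$ over any base,
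which proves the first claim.

Let $M$ be the affine scheme of solutions of \eqref{eq:cm} with $V=k^n$.
The cokernel of the derivative of the equation is dual to a space of
endomorphisms that commute with $X$ and~$Y$ and kill~$u$.
This space is zero, so $M$ is smooth.
For each choice of $n$ words in $X$ and~$Y$,
the points at which these words carry $u$ to a basis form an open subset of~$M$,
which is equivariantly the product of $\GL_n$ with a slice.
These open subsets cover~$M$.
Hence $M$ is a $\GL_n$-torsor over a smooth scheme~$\cC_n$,
and $\cC_n$ represents the functor.
All orbits have the same dimension and so are closed.
Therefore $\cC_n$ is the spectrum of the ring of invariants of~$M$.
\end{proof}

\subsection{Nilpotent locus}\label{sec:cm:nil}
Let $\Gm$ act on~$\cC_n$ by $\lambda\cdot(X,Y)=(\lambda^{-1}X,\lambda Y)$.

\begin{lemma}\label{lem:limit}
A point of~$\cC_n$ has a limit as $\lambda\to0$ if and only if $X$ is nilpotent.
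There are finitely many fixed points, and all of them are rational over~$k$.
\end{lemma}

\begin{proof}
If the limit exists then the characteristic polynomial of $\lambda^{-1}X$ converges,
so $X$ is nilpotent.
Conversely, consider a datum over~$K$ with $X$ nilpotent.
Multiplying \eqref{eq:cm} by an endomorphism~$Z$ that commutes with~$X$
and taking traces gives
\begin{equation}\label{eq:trace}
w(Zu)=\tr Z.
\end{equation}

Decompose $V$ into cyclic $K[X]$-modules with generators~$e_i$ and dimensions~$h_i$.
By \eqref{eq:trace}, applied to the projection onto a summand,
every component of~$u$ is nonzero, and this holds for every such decomposition.
After changing generators we may write $u=\sum_iX^{a_i}e_i$ with $0\leq a_i<h_i$.
Put $b_i=h_i-1-a_i$.
If $a_i\leq a_j$ and $b_i\geq b_j$ for some $i\neq j$,
then replacing $e_i$ by $e_i+X^{a_j-a_i}e_j$ gives a decomposition
in which the $j$th component of~$u$ vanishes.
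As this is impossible, we can order the summands so that
\[
a_1>a_2>\cdots\qquad\text{and}\qquad b_1>b_2>\cdots.
\]

Grade $V$ by giving $X^me_i$ the degree $m-a_i$.
Then $X$ has degree~$1$ and $u$ has degree~$0$.
The commutant of~$X$ is spanned by maps $e_i\mapsto X^me_j$
with $m\geq\max(0,h_j-h_i)$.
Such a map has degree $m+a_i-a_j\geq\max(a_i-a_j,\,b_j-b_i)\geq0$.
So no nonzero endomorphism of negative degree commutes with~$X$.

Equation \eqref{eq:trace} shows that $w(X^{a_i}e_i)=h_i$
and that $w$ vanishes on the part of~$V$ of positive degree.
Hence all homogeneous components of $u\otimes w$ have nonnegative degree.
By \eqref{eq:cm}, the components $Y_j$ of~$Y$ of degree $j<-1$
commute with~$X$, so they are zero.
Now conjugate the datum $(\lambda^{-1}X,\lambda Y,u,w)$
by the automorphism that acts by $\lambda^j$ in degree~$j$.
The result converges as $\lambda\to0$ to $(X,Y_{-1},u,w_0)$,
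where $w_0$ is the component of~$w$ in degree zero.

The matrices of $X$, $u$, and~$w_0$ have entries in the prime field
and depend only on the integers $a_i$ and~$b_i$.
The same is true of~$Y_{-1}$, since it is the unique solution of degree~$-1$
of the linear equation $XY_{-1}-Y_{-1}X+1=u\otimes w_0$.
Every fixed point is its own limit, so the last claim follows.
\end{proof}

Let $\cN_n\subseteq\cC_n$ be the reduced locus on which $X$ is nilpotent.
By the lemma it is the attractor of a $\Gm$-action on a smooth affine variety,
so it is smooth \cite{bb,drinfeld}.
The following standard fact applies to~$\cN_n$,
and also to its twisted forms and fixed loci.

\begin{lemma}\label{lem:cell}
Let $\Gm$ act on a smooth affine $K$-variety with finitely many fixed points,
in such a way that every point has a limit as $\lambda\to0$.
Then each connected component contains a unique fixed point
and is an affine space over the residue field of that point.
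\end{lemma}

\begin{proof}
The coordinate ring is graded in nonnegative degrees.
Its part of degree zero is the coordinate ring of the fixed locus,
which is smooth and finite, hence \'etale.
A positively graded algebra over a field that is smooth at its vertex
is a polynomial ring, by the graded Nakayama lemma.
\end{proof}

In particular $\cN_n$ is a disjoint union of affine spaces over~$k$,
which we call its \emph{cells}.

Every datum is assembled from nilpotent ones.
Given distinct scalars~$\alpha_i$ and points $z_i=(V_i,X_i,Y_i,u_i,w_i)$ of~$\cN_{r_i}$, put
\[
V=\bigoplus_iV_i,\qquad X=\bigoplus_i(\alpha_i+X_i),\qquad u=(u_i),\qquad w=(w_i).
\]
There is a unique~$Y$ with diagonal blocks~$Y_i$ that satisfies \eqref{eq:cm},
because the equation for an off-diagonal block is
\[
(\alpha_i-\alpha_j)Y_{ij}+X_iY_{ij}-Y_{ij}X_j=u_i\otimes w_j
\]
and the left side is an invertible linear function of~$Y_{ij}$.
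This \emph{assembly} construction defines a morphism
$\OConf_m(\A^1)\times\prod_{i=1}^m\cN_{r_i}\to\cC_n$, where $n=\sum_i r_i$.
It is unchanged by reordering the indices.

\begin{lemma}\label{lem:assembly}
Over a separably closed field, each point of~$\cC_n$ is assembled from
a unique unordered family of pairs $(\alpha_i,z_i)$ with $r_i\geq1$.
\end{lemma}

\begin{proof}
The $V_i$ must be the generalized eigenspaces of~$X$.
The diagonal blocks of \eqref{eq:cm} say that each of them is a Calogero--Moser datum,
and the other blocks determine the rest of~$Y$.
\end{proof}

\subsection{Two involutions}\label{sec:cm:inv}
Dualizing \eqref{eq:cm} shows that the formulas
\[
\iota_\pm(V,X,Y,u,w)=(V^*,\pm X^*,\mp Y^*,w,u)
\]
define two involutions of~$\cC_n$.
They commute with~$\Gm$ and preserve~$\cN_n$.
Let $\cC_n^\pm$ and $\cN_n^\pm$ be the fixed loci, which are smooth.

Over $\cC_n^\pm$ there is a unique isomorphism $b\colon V\to V^*$
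from the universal datum to its image under~$\iota_\pm$.
The transpose of~$b$ is another such isomorphism,
so $b$ is a nondegenerate symmetric bilinear form.
Its determinant defines a double cover~$d$ of~$\cC_n^\pm$.
On $\cC_n^+$ the operator $X$ is self-adjoint and $Y$ is skew-adjoint,
and on $\cC_n^-$ the roles are reversed.
The automorphism $(X,Y)\mapsto(Y,-X)$ of~$\cC_n$
carries one locus to the other without changing~$b$.
Therefore
\begin{equation}\label{eq:duality}
[\cC_n^+,d]=[\cC_n^-,d].
\end{equation}

\begin{example}
On the open subset of $\cC_n^+$ where $X$ has distinct eigenvalues~$x_i$,
the form~$b$ is the trace form of $K[X]$,
and $Y$ is the matrix with off-diagonal entries $1/(x_i-x_j)$ and zero diagonal.
This open subset is $(\Conf_n(\A^1),\sgn)$.
For $n=2$ it is all of~$\cC_2^+$,
and the characteristic polynomial of~$Y$ is $T^2+(x_1-x_2)^{-2}$.
The discriminant of~$X$ has become the constant term of~$Y$.
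\end{example}

We next define the local factors of our Euler products.
The first two are
\[
P_\pm=1+\sum_{r\geq1}[\cN_r^\pm,d]\,t^r.
\]
For the third, let $Q_m$ be the quotient of $\Gm\times\cN_m$
by the free involution $(y,z)\mapsto(-y,\iota_-z)$,
regarded as a variety over $\Gm$ through $s=y^2$, and put
\[
Q=1+\sum_{m\geq1}[Q_m,\langle-s\rangle^m]\,t^{2m}\in\cR(\Gm)[[t]].
\]
Let $\delta\in\cR(\Gm)$ be the class of the squaring map $\Gm\to\Gm$, with trivial cover.
Let $\mathcal S\subseteq\cR(\Gm)$ be the additive span of the elements
$\ell$, $\ell\langle s\rangle$, and~$\ell\delta$, where $\ell$ is a monomial.
It is a subring, because $\langle s\rangle\delta=\delta$ and $\delta^2=2\delta$.

\begin{lemma}\label{lem:local}
The coefficients of $P_\pm$ lie in~$\cT_0$, and $P_+\equiv1+t$ modulo~$t^2$.
The coefficients of~$Q$ lie in~$\mathcal S$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:limit} and~\ref{lem:cell},
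the variety $\cN_r^\pm$ is a disjoint union of affine spaces over~$k$.
A double cover of an affine space is pulled back from~$k$,
so each component contributes a monomial.
The variety $\cN_1^+$ is the single point $X=Y=0$, $u=w=1$, at which $b=1$.

The involution $\iota_-$ permutes the cells of~$\cN_m$.
A pair of exchanged cells of dimension~$e$ contributes $\LL^e\delta$ to~$[Q_m]$.
A stable cell of dimension~$e$ contributes a family
whose fibers are $\Gm$-equivariant forms of the cell.
These fibers are affine spaces by Lemma~\ref{lem:cell},
so the contribution is $\LL^e$ by Lemma~\ref{lem:fiber}.
\end{proof}

\subsection{The key lemma}\label{sec:cm:key}
We now expand both sides of \eqref{eq:duality} according to the spectrum of~$X$.

\begin{lemmax}\label{key}
In $\cR[[t]]$ we have
\[
\Eul_{\A^1}(P_+)=P_-\cdot\Eul_{\Gm}(Q).
\]
\end{lemmax}

\begin{proof}
We show that the two sides are the generating series
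of $[\cC_n^+,d]$ and $[\cC_n^-,d]$.
If a point of~$\cC_n$ is assembled from the family $(\alpha_i,z_i)$,
then its image under $\iota_\pm$ is assembled from
the family $(\pm\alpha_i,\iota_\pm z_i)$.

By Lemma~\ref{lem:assembly}, the point is fixed by~$\iota_+$
if and only if each $z_i$ lies in~$\cN_{r_i}^+$.
So assembly defines a morphism from the variety of labeled configurations for~$P_+$
of total weight~$n$ to~$\cC_n^+$, bijective on points over every field.
Consider a $K$-point, and let $E_r$ be the \'etale algebra
of the eigenvalues of multiplicity~$r$.
The generalized eigenspaces of~$X$ are mutually orthogonal,
so $b$ is the orthogonal sum over~$r$ of the transfers from~$E_r$
of the forms on the labels.
By \eqref{eq:transfer}, its determinant is the cover appearing in \eqref{eq:fiber}.
Lemma~\ref{lem:fiber} now gives
\[
\sum_{n\geq0}[\cC_n^+,d]\,t^n=\Eul_{\A^1}(P_+).
\]

The point is fixed by $\iota_-$ if and only if
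its label at the eigenvalue~$0$, if there is one, lies in some~$\cN_r^-$,
and its other labels come in pairs $(y,z)$ and $(-y,\iota_-z)$.
Such a pair is a point of some~$Q_m$ above $s=y^2$, and it contributes $2m$ to the size.
So the points of $\cC_n^-$ correspond, again through a morphism,
to a point of some $\cN_r^-$ together with
a labeled configuration for~$Q$ of total weight $n-r$.

It remains to compare the covers.
Write $V=V_0\perp V'$ with $X$ nilpotent on~$V_0$ and invertible on~$V'$.
On~$V'$ the form $b(X\cdot,\cdot)$ is alternating and nondegenerate,
so its determinant is a square.
Hence, modulo squares,
\[
\det b|_{V'}=\det X|_{V'}=\prod_s(-s)^{m_s},
\]
where $m_s$ is the common multiplicity of the eigenvalues $\pm\sqrt s$.
This is the cover in the definition of $\Eul_{\Gm}(Q)$, since all weights are even.
Therefore
\[
\sum_{n\geq0}[\cC_n^-,d]\,t^n=P_-\cdot\Eul_{\Gm}(Q),
\]
and \eqref{eq:duality} finishes the proof.
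\end{proof}

\section{Discriminants}\label{sec:disc}
In this section we compute the class of the sign cover
of the configuration space of~$\A^N$.
Sections~\ref{sec:disc:ind} and~\ref{sec:disc:count} treat the line,
and Section~\ref{sec:disc:higher} deduces the general case.
Put
\[
u_n=[\Conf_n(\A^1),\sgn],\qquad
U(t)=\sum_{n\geq0}u_nt^n=\Eul_{\A^1}(1+t).
\]
Thus $u_n$ is the class of the variety of monic separable polynomials~$f$ of degree~$n$,
with the cover $\langle\disc f\rangle$.

\subsection{Induction on the degree}\label{sec:disc:ind}
We will factor power series in the following way.
Suppose that a ring is additively spanned by a set~$\Sigma$,
and that for each $x\in\Sigma$ and $r\geq1$
we have chosen a series over the ring that begins $1+xt^r$.
Then every series with constant term~$1$ is a $t$-adically convergent product
of integer powers of the chosen series:
one removes the lowest nonconstant term repeatedly.
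The same applies to series in~$t^2$, using only even~$r$.

\begin{lemma}\label{lem:tate}
The classes $u_n$ lie in~$\cT$.
\end{lemma}

\begin{proof}
We first show that the right side of Lemma~\ref{key} lies in $\cT[[t]]$.
For $P_-$ this is Lemma~\ref{lem:local}.
For~$Q$, consider the series
\[
\sum_{j\geq0}\sigma^j_{\Gm}(W,a)\,\ell^jt^{rj},
\qquad\text{$r$ even and $\ell$ a monomial},
\]
in three cases: $W=\Gm$ with $a=1$; $W=\Gm$ with $a=s$;
and $W\to\Gm$ the squaring map, with $a=1$.
In the first two cases $\sigma^j_{\Gm}(W,a)$ is $1$ and $\langle s\rangle^j$.
In the third it is $\lceil j/2\rceil\delta$ for odd~$j$
and $1+(j/2)\delta$ for even~$j$.
So these series have coefficients in~$\mathcal S$,
and they begin with $1+\ell t^r$, $1+\ell\langle s\rangle t^r$, and $1+\ell\delta t^r$.
Hence $Q$ is a convergent product of their integer powers.
Their Euler products lie in $\cT[[t]]$ by Lemma~\ref{lem:values}(2) and \eqref{eq:sym},
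and so $\Eul_{\Gm}(Q)$ does too, by Lemma~\ref{lem:hom}.

Next, by Lemma~\ref{lem:local}, the series $P_+/(1+t)$ is a convergent product
of integer powers of the series $1+\ell t^r$ with $r\geq3$ odd
and $(1-\ell t^r)^{-1}$ with $r\geq2$ even.
By Lemma~\ref{lem:values}, their Euler products over~$\A^1$ are
$U(\ell t^r)$ and $(1-\LL\ell t^r)^{-1}$, respectively.
Lemma~\ref{key} therefore takes the form
\[
U(t)=H(t)\prod_{r\geq3\text{ odd}}\ \prod_\ell U(\ell t^r)^{m(r,\ell)},
\]
where $H\in\cT[[t]]$, the exponents are integers,
and only finitely many monomials~$\ell$ occur for each~$r$.
The coefficient of~$t^n$ on the right involves $u_j$ only for $j\leq n/3$.
The lemma follows by induction on~$n$.
\end{proof}

\subsection{Point counts}\label{sec:disc:count}
Over the prime field, an element of~$\cT$ is determined by its point counts.
This lets us identify $u_n$ without computing the local factors.

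\begin{theorem}\label{thm:line}
For $n\geq2$ we have $u_n=\LL^{n-1}\gamma$.
\end{theorem}

\begin{proof}
We may assume that $k$ is a prime field.
By Lemma~\ref{lem:tate} there are a finite subgroup
$\Gamma\subseteq k^\times/k^{\times2}$ and integer polynomials $f_c$ and~$g$ such that
\[
u_n=\sum_{c\in\Gamma}f_c(\LL)\langle c\rangle+g(\LL)\gamma.
\]
This identity specializes to $\mathbb F_q$ for every power~$q$ of the characteristic
if $k$ is finite, and, by spreading out, for almost every prime~$q$ if $k=\Q$.

Let $\chi_q$ be the quadratic character of~$\mathbb F_q$.
The signed count $[Z,d]\mapsto\sum_{z\in Z(\mathbb F_q)}\chi_q(d(z))$
is a ring homomorphism that kills~$\gamma$.
It also kills~$u_n$.
Indeed, $\chi_q(\disc f)=(-1)^n\mu(f)$ by the formula of Pellet and Stickelberger
\cite{swan}, and $\sum_f\mu(f)t^{\deg f}=1-qt$, the sum being over monic~$f$.
Hence
\[
\sum_{c\in\Gamma}f_c(q)\chi_q(c)=0.
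\]
Each character of~$\Gamma$ equals $\chi_q$ for infinitely many of our~$q$.
For $k=\Q$ this follows from quadratic reciprocity and Dirichlet's theorem,
and for finite~$k$ one chooses the parity of the exponent of~$q$.
By the independence of characters, every $f_c$ is zero.
The unsigned count now gives $g(q)(q-1)=q^n-q^{n-1}$ for infinitely many~$q$,
so $g(\LL)=\LL^{n-1}$.
\end{proof}

By \eqref{eq:sym}, the theorem is equivalent to the factorization
\begin{equation}\label{eq:U}
U(t)=(1+\LL t)\sum_{j\geq0}\sigma^j(\Gm,s)\,\LL^jt^{2j}.
\end{equation}

\subsection{Higher dimension}\label{sec:disc:higher}
Both factors in \eqref{eq:U} have known Euler products,
so we can add one dimension at a time.

\begin{theorem}\label{thm:higher}
For $n\geq2$ and $N\geq1$,
\[
[\Conf_n(\A^N),\sgn]=\LL^{N(n-1)}(1+\LL+\cdots+\LL^{N-1})\,\gamma.
\]
In particular, $\OConf_n(\A^N)/\Alt_n$ and $\Conf_n(\A^N)$
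both have class $\LL^{Nn}-\LL^{N(n-1)}$ in $\Kvar$.
\end{theorem}

\begin{proof}
Let $C_N(t)=\Eul_{\A^N}(1+t)$ be the generating series of the left side.
A configuration in $\A^N\times\A^1$ is a configuration in~$\A^N$
labeled by nonempty configurations in~$\A^1$.
The covers correspond, by \eqref{eq:transfer} applied to trace forms.
So $C_{N+1}=\Eul_{\A^N}(U)$ by Lemma~\ref{lem:fiber}.
Inserting \eqref{eq:U} and using the three parts of Lemma~\ref{lem:values},
we find that
\begin{align*}
C_{N+1}(t)&=C_N(\LL t)\sum_{j\geq0}\sigma^j(\A^N\times\Gm,s)\,\LL^jt^{2j}\\
&=C_N(\LL t)\Bigl(1+\sum_{j\geq1}\LL^{(N+2)j-1}\gamma\,t^{2j}\Bigr).
\end{align*}
Since $C_0=1+t$ and $\gamma^2=(\LL-1)\gamma$, induction on~$N$ shows that
for $n\geq2$ the coefficient of~$t^n$ in~$C_N$ lies in $\Z[\LL]\gamma$.

The map $\base$ sends the last factor to $(1-\LL^{N+1}t^2)/(1-\LL^{N+2}t^2)$.
By induction again,
\[
\base(C_N)=\frac{1-\LL^Nt^2}{1-\LL^Nt},
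\]
whose coefficient of~$t^n$ is $\LL^{Nn}-\LL^{N(n-1)}$ for $n\geq2$.
As $\Z[\LL]$ is a polynomial ring and $\base(\gamma)=\LL-1$,
this determines the coefficient of~$t^n$ in~$C_N$.
The last assertion follows from Lemma~\ref{lem:gamma}.
\end{proof}

\section{Synthesis}\label{sec:synth}
It remains to restore the points with nontrivial stabilizers.
We do this first for the quotient stack and then for the quotient variety,
and we end with an extension of Theorem~\ref{thmA} to other groups.

\subsection{Proof of Theorem~\ref{thmA}}
The following lemma recovers a classifying stack from configuration spaces.
It uses the stratification by stabilizers from \cite{ekedahl_finite},
with the dimension~$N$ as a variable.

\begin{lemma}\label{lem:poly}
Let $G$ be a finite group with a homomorphism to~$\Sy_n$.
There is a polynomial $\Phi\in\Kst[T]$ of degree at most~$n$,
with $[BG]$ as its coefficient of~$T^n$, such that for every $N\geq1$
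the quotient stack of $\OConf_n(\A^N)$ by~$G$ has class $\Phi(\LL^N)$.
The polynomial is determined by these values.
\end{lemma}

\begin{proof}
For a partition $\pi$ of the set $\{1,\dots,n\}$ into $j$ blocks,
let $O_\pi\subseteq(\A^N)^n$ be the locus on which two coordinates are equal
exactly when their indices lie in the same block.
Let $H\subseteq G$ be a subgroup that preserves~$\pi$.
We claim that the quotient stack of~$O_\pi$ by~$H$ has class
$[BH]\,\LL^{Nj}$ plus a polynomial in~$\LL^N$ of degree less than~$j$,
with coefficients independent of~$N$.

The closure of~$O_\pi$ is a linear representation of~$H$ of dimension~$Nj$,
so its quotient stack is a vector bundle over~$BH$, of class $[BH]\,\LL^{Nj}$.
The boundary is the union of the $O_{\pi'}$ for the partitions $\pi'$
strictly coarser than~$\pi$.
Each $H$-orbit of such partitions contributes
the quotient stack of one $O_{\pi'}$ by the stabilizer of $\pi'$ in~$H$.
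The claim follows by induction on~$j$,
and the partition into singletons gives the existence of~$\Phi$.

For uniqueness, the Vandermonde determinant of $\LL,\LL^2,\dots,\LL^{n+1}$
is a product of elements $\LL^i-\LL^j$ with $i\neq j$, and these are units in $\Kst$.
\end{proof}

Now take $G=\Alt_n$.
It acts freely on $\OConf_n(\A^N)$, so the quotient stack is the quotient variety.
By Theorem~\ref{thm:higher}, $\Phi(\LL^N)=\LL^{Nn}-\LL^{N(n-1)}$ for every $N\geq1$.
Hence $\Phi=T^n-T^{n-1}$, and $[B\Alt_n]=1$. \qed

\subsection{Proof of Theorem~\ref{thmB}}
Consider the morphism
\[
(\A^N)^n/\Alt_n\to\Sym^n\A^N.
\]
Over $\Conf_n(\A^N)$, its source and target have the same class
by Theorem~\ref{thm:higher}.
Over the complement it is bijective on points with values in any field.
Indeed, since $n!$ is invertible, the points of either quotient
over a separably closed field are the orbits,
and a tuple with a repeated entry is fixed by a transposition,
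so that its $\Sy_n$-orbit is a single $\Alt_n$-orbit.
Therefore $[(\A^N)^n/\Alt_n]=[\Sym^n\A^N]$.
The latter class is $\LL^{Nn}$ by Totaro's lemma,
which says that $[\Sym^n(\A^1\times W)]=\LL^n[\Sym^nW]$ when $n!$ is invertible
\cite[Lemma~4.4]{goettsche}, \cite[Section~2]{ekedahl_finite}.

For the hypersurface $y^2=c\disc(f)$, the locus $y\neq0$ has class
\[
\tot(\langle c\rangle u_n)=\tot(\LL^{n-1}\gamma)=\LL^n-\LL^{n-1}
\]
by Theorem~\ref{thm:line} and Lemma~\ref{lem:gamma}.
The locus $y=0$ is the complement of $\Conf_n(\A^1)$ in~$\A^n$,
which has class~$\LL^{n-1}$. \qed

\subsection{Application to fiber products}
Theorem~\ref{thm:higher} says more than Theorem~\ref{thmA},
because it places the sign cover in the ideal generated by~$\gamma$,
and this ideal absorbs every other double cover.

\begin{corollary}
Let $n\geq2$ with $n!$ invertible in~$k$.
Let $H$ be a finite group with a character $\varepsilon\colon H\to\{\pm1\}$,
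and let $G\subseteq\Sy_n\times H$ be the kernel of $\sgn\cdot\,\varepsilon$.
Then $[BG]=[BH]$ in $\Kst$.
\end{corollary}

\begin{proof}
Embed $H$ in some $\GL_m$, and let $d$ be the double cover
of $Z=\GL_m/H$ defined by~$\varepsilon$.
The variety $(\OConf_n(\A^N)\times\GL_m)/G$ is the total space
of the cover $\sgn\cdot\,d$ of $\Conf_n(\A^N)\times Z$.
By Theorem~\ref{thm:higher} and Lemma~\ref{lem:gamma},
its class is $(\LL^{Nn}-\LL^{N(n-1)})[Z]$.

This variety is also a $\GL_m$-torsor over
the quotient stack of $\OConf_n(\A^N)$ by~$G$,
and $Z$ is a $\GL_m$-torsor over~$BH$.
Classes are multiplicative in $\GL_m$-torsors
and $[\GL_m]$ is a unit \cite[Section~1]{ekedahl_stacks}.
So the polynomial of Lemma~\ref{lem:poly} is $(T^n-T^{n-1})[BH]$,
and $[BG]=[BH]$.
\end{proof}

Theorem~\ref{thmA} is the case where $H$ is trivial.
Taking $H=\Sy_m$ and using Ekedahl's formula $[B\Sy_m]=1$,
we also obtain the expected class formula
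for the intransitive subgroups $(\Sy_n\times\Sy_m)\cap\Alt_{n+m}$.

\end{document}
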